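\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[Moduli spaces of foliations by curves]{Quasi-projectivity of moduli spaces of foliations by curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand\cC{{\mathcal{C}}}
\newcommand\cI{{\mathcal{I}}}
\newcommand\cJ{{\mathcal{J}}}
\newcommand\cK{{\mathcal{K}}}
\newcommand\cM{{\mathcal{M}}}
\newcommand\cN{{\mathcal{N}}}
\newcommand\cO{{\mathcal{O}}}
\newcommand\cZ{{\mathcal{Z}}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
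\newcommand\sF{{\mathscr{F}}}
\newcommand\sG{{\mathscr{G}}}
\newcommand\fm{{\mathfrak{m}}}
\newcommand\fp{{\mathfrak{p}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}

\begin{abstract}
We construct, in every dimension, moduli spaces of log canonical foliations by curves $\sF$ on klt varieties $X$ polarized by $K_X+sK_\sF$, and we prove that they are quasi-projective. The main step is a weak positivity theorem for families of foliations over an arbitrary quasi-projective base. As an application, birational classes of minimal foliations by curves of general type correspond to distinct points of these moduli spaces.
\end{abstract}

\maketitle

\section{Introduction}
A foliated surface of general type has a unique canonical model (see \cite{McQ08} and \cite{Bru15}), and one would like these models to be the points of an algebraic moduli space. For a fixed Hilbert function, Hacon and Langer \cite{HL21} proved birational boundedness. Chen \cite{Che21a} proved the boundedness of the minimal partial du Val resolutions, which are klt surfaces polarized by a divisor $K_X+sK_\sF$. (See also \cite{Che21b} and \cite{SS23}.) Spicer, Svaldi and Velazquez \cite{SSV25} then constructed a Deligne--Mumford stack of stable foliated surfaces, allowing semi-log canonical singularities, and proved the existence of stable limits for families with normal generic fiber.

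The construction of \cite{SSV25} is confined to surfaces, because it uses resolution of singularities and the minimal model program for foliations in one dimension more. It also provides no ample line bundle on the moduli space. Its authors point out that it is unclear whether the Hodge-theoretic positivity theorems used for varieties have analogues for foliations. This difficulty is not formal. The variety $X$ is often rational, so Viehweg's theory \cite{Vie95} does not apply, and separated moduli spaces of polarized manifolds need not be quasi-projective \cite{Kol06}.

We treat both problems for foliations by curves on klt varieties. Fix positive integers $n$, $N$, $s$ and $v$. We call $(X,\sF)$ \emph{stable of type $(n,N,s,v)$} if
\begin{itemize}
\item $X$ is a projective klt variety of dimension $n$ and $\sF$ is a log canonical foliation by curves on $X$;
\item $NK_X$ and $NK_\sF$ are Cartier;
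\item $K_X+sK_\sF$ and $K_X+(s+1)K_\sF$ are ample, and $(K_X+sK_\sF)^n\leq v$.
\end{itemize}
When $K_\sF$ is nef, the second ampleness condition follows from the first. Our main result is the following. (See Theorems~\ref{stack} and~\ref{qp}.)

\begin{thm}\label{main}
Stable foliated varieties of type $(n,N,s,v)$ form a separated Deligne--Mumford stack of finite type over $\bC$. Its coarse moduli space is a quasi-projective scheme.
\end{thm}

The statement concerns the moduli space itself, and not only its normalization. It rests on the following analogue of Viehweg's weak positivity theorem, in which the base may be arbitrarily singular. (See Theorems~\ref{wp_line} and~\ref{wp_bundle}.)

\begin{thm}\label{main_wp}
Let $f:(X,\sF)\to T$ be a family of log canonical foliations by curves on klt varieties over a quasi-projective scheme. Suppose that $L=K_{X/T}+sK_\sF$ is $f$-ample for a rational number $s>0$. Then $L$ is weakly positive, and so is $f_*\cO_X(mL)$ for every sufficiently large and divisible $m$.
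\end{thm}

As an application, we extend the minimal partial du Val resolution to all dimensions, which shows that these moduli spaces classify foliations up to birational equivalence. (See Theorem~\ref{model}.)

\begin{thm}
Let $\sF_1$ be a foliation by curves with canonical singularities on a projective klt variety, with $K_{\sF_1}$ nef and big. Its birational class contains a distinguished stable model, unique up to isomorphism. Hence the birational classes whose distinguished model has a given type correspond to distinct points of a quasi-projective moduli space.
\end{thm}

The new ingredient is Proposition~\ref{key}, which produces sections of multiples of $H+K_\sF$ with small multiplicity from sections of multiples of an ample $H$. The sections are Wronskians along the leaves. Positivity arguments with Wronskians go back to Arakelov \cite{Ara71}, and jets along leaves are central in \cite{BM16}. A Wronskian, however, may vanish to high order at a singular point of $\sF$. To overcome this we encode all sections in one convex function, in the manner of \cite{WN14} and \cite{BC11}, and we show that Wronskians force this function to be monotone in one direction. The remaining steps adapt ideas of Viehweg \cite{Vie95} and Koll\'ar \cite{Kol90} and use the moduli theory of stable pairs. The proofs of Theorems~\ref{main} and~\ref{main_wp} use neither resolution of singularities of foliations nor the foliated minimal model program.

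We do not construct a modular compactification, and we do not treat foliations of higher rank or varieties which are not klt.

\section{Preliminaries}
Schemes are separated and of finite type over $\bC$, and points are closed unless stated otherwise. We often write $\bQ$-line bundles additively and omit pullbacks from a base.

\subsection{Foliations by curves}\label{cover}
A \emph{foliation by curves} $\sF$ on a normal variety $X$ is a saturated rank one subsheaf $T_\sF=\cO_X(-K_\sF)$ of $T_X$. Equivalently, it is a map $\Omega_X\to\cO_X(K_\sF)$ which is surjective in codimension one. Suppose that $NK_\sF$ is Cartier, so that the discrepancies $a(E,\sF)$ are defined. The foliation is \emph{canonical} if $a(E,\sF)\geq0$ for all divisors $E$ over $X$. It is \emph{log canonical} if $a(E,\sF)\geq 0$ for invariant $E$ and $a(E,\sF)\geq-1$ for all other $E$.

A local generator of $\cO_X(NK_\sF)$ defines a cyclic cover
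\[W=\Spec\bigoplus_{j=0}^{N-1}\cO_X(jK_\sF),\]
which is normal and \'etale in codimension one. The foliation induced on $W$ is generated by a derivation $\partial$ of $\cO_W$ whose $N$-th tensor power is dual to the chosen generator. A point $w\in W$ is \emph{fixed} if $\partial\cO_{W,w}\subset\fm_w$. It is \emph{nilpotent} if moreover $\partial$ acts nilpotently on $\fm_w/\fm_w^2$.

\begin{thm}[{\cite[Fact I.ii.4]{MP13}; see also \cite[Section 3]{CS26}}]\label{nilp}
The foliation $\sF$ is log canonical if and only if these covers have no nilpotent point.
\end{thm}

For a nonzero germ $h$ at a point $p$, let $\ord_ph$ be the largest $k$ with $h\in\fm_p^k$.

\begin{thm}[{\cite{Izu85}, \cite[Theorem 3.1]{Li18}}]\label{izumi}
Let $p$ be a point of a normal variety $X$.
\begin{enumerate}
\item If $y$ is a point over $p$ on a resolution of $X$, then there is a constant $C$ with $\ord_yh\leq C\ord_ph$ for all nonzero $h\in\cO_{X,p}$.
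\item If $X$ is klt, then there is a constant $c>0$ such that the log canonical threshold at $p$ of any nonzero $h\in\fm_p$ is at least $c/\ord_ph$.
\end{enumerate}
\end{thm}

\subsection{Families}
The following definition is modeled on \cite{SSV25}.

\begin{defn}\label{family}
A \emph{family of foliations} $f:(X,\sF)\to T$ of index $N$ consists of a flat projective morphism $f$, a coherent sheaf $\cK$ flat over $T$, and a map $\Omega_{X/T}\to\cK$, with the following properties.
\begin{enumerate}
\item Each fiber $X_t$ is a klt variety, the map $\Omega_{X_t}\to\cK_t=\cO_{X_t}(K_{\sF_t})$ is a foliation by curves $\sF_t$, and $NK_{X_t}$ and $NK_{\sF_t}$ are Cartier.
\item The reflexive powers $\omega_{X/T}^{[j]}$ and $\cK^{[j]}$ are flat over $T$ and commute with base change for all $j$.
\end{enumerate}
The family is \emph{locally stable} if every $\sF_t$ is log canonical.
\end{defn}

We write $K_{X/T}$ and $K_\sF$ for the resulting $\bQ$-line bundles. Let $X^\circ$ be the smooth locus of $f$. Then $\cK$ is invertible on $X^\circ$. Since the fibers are normal, sections of line bundles extend uniquely from $X^\circ$ to $X$.

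For surfaces, the next lemma is contained in \cite{SSV25}.

\begin{lem}\label{open}
In a family of foliations, the set of $t\in T$ such that $\sF_t$ is log canonical is open. If the family is locally stable and $T$ is a smooth curve, then the foliation on the total space $X$ is log canonical.
\end{lem}
\begin{proof}
Locally on $X$, form $W=\Spec\bigoplus_{j=0}^{N-1}\cK^{[j]}$. Its fibers over $T$ are the covers of Section~\ref{cover}, and $\partial$ is an $\cO_T$-linear derivation of $\cO_W$. Since $\partial$ kills $\cO_T$, a point is nilpotent on $W$ if and only if it is nilpotent on its fiber. This gives the second assertion.

The set of nilpotent points is constructible. As $f$ is proper, it suffices to show that this set is closed, and we may check this along curves. After a base change, $T$ is a smooth curve and $W$ is normal. Let $Z\subset W$ be an irreducible curve whose general point is nilpotent, let $w\in Z$, and let $\fp\subset\cO_{W,w}$ be the ideal of $Z$. Then $\partial\cO_{W,w}\subset\fp$. The derivation acts $\cO_Z$-linearly on $\fp/\fp^2$, and nilpotently at the generic point of $Z$. So for every $k$ there is a $j$ such that $\partial^j\cO_{W,w}$ lies in the symbolic power $\fp^{(k)}$.

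On a resolution of $W$, choose a subvariety mapping onto $Z$ and a point $y$ on it over $w$. Elements of $\fp^{(k)}$ have order at least $k$ at $y$. By Theorem~\ref{izumi}(1), $\fp^{(k)}\subset\fm_w^2$ for large $k$. Hence $w$ is nilpotent.
\end{proof}

\subsection{Weak positivity}
On a quasi-projective scheme, the sum of an ample and a semiample $\bQ$-line bundle is ample. If $H$ is ample and $D$ is arbitrary, then $H+\epsilon D$ is ample for small rational $\epsilon$. Ampleness can be checked on the reduced scheme, or after a finite flat surjective pullback \cite[4.5 and 6.6]{EGA2}.

\begin{defn}
A $\bQ$-line bundle $D$ on a quasi-projective scheme is \emph{weakly positive} if $D+H$ is ample for every ample $\bQ$-line bundle $H$. A vector bundle $E$ is \emph{weakly positive} if $\cO(1)$ is weakly positive on $\bP(E)=\Proj\Sym E$.
\end{defn}

The facts above immediately give the following.

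\begin{lem}\label{basic}
\begin{enumerate}
\item A nef $\bQ$-line bundle on a projective scheme is weakly positive. Weak positivity is preserved by arbitrary pullbacks.
\item Weak positivity can be checked on the reduced scheme, or after a finite flat surjective pullback.
\item If $D+\epsilon D'$ is weakly positive for arbitrarily small $\epsilon>0$, then so is $D$.
\item If $D$ is weakly positive and ample over a base $T$, and $A$ is ample on $T$, then $D+A$ is ample.
\end{enumerate}
\end{lem}

\subsection{Stable pairs}
We use the following results of \cite{Fuj18}, \cite{KP17} and \cite[Chapters 2, 3 and 8]{Kol23}.

\begin{thm}\label{ksba}
Stable pairs with fixed dimension, coefficients and volume form a proper Deligne--Mumford stack with projective coarse space. On the universal family, the relative log canonical divisor is nef. When the boundary is zero, the direct image of the relative canonical sheaf is a nef vector bundle which commutes with base change.
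\end{thm}

We only apply this to flat projective morphisms $g:Z\to T$ with $T$ reduced, equipped with a rational multiple $\Delta\geq0$ of a relative Cartier divisor, such that all $(Z_t,\Delta_t)$ are klt and $K_{Z/T}+\Delta$ is $\bQ$-Cartier and $g$-ample. Such a family is a pullback of a universal family. So $K_{Z/T}+\Delta$ is weakly positive if $T$ is quasi-projective, by Lemma~\ref{basic}(1).

\subsection{Semigroups}
\begin{thm}[{see \cite[Theorem 1.6]{KK12}}]\label{semigroup}
Let $\Gamma\subset\bZ^d$ be a semigroup and $\Lambda$ the group it generates. Let $\cC$ be the interior, in $\Lambda\otimes\bR$, of the convex cone spanned by $\Gamma$. If $Z\subset\cC$ is compact, then $mZ\cap\Lambda\subset\Gamma$ for all sufficiently large $m$.
\end{thm}

\section{Positivity for families of foliations}
\subsection{Wronskians}
For a derivation $\partial$ we put $\Wr(h_1,\dots,h_k)=\det(\partial^{i-1}h_j)_{1\leq i,j\leq k}$. Multiplying every $h_j$ by a unit $u$ multiplies $\Wr$ by $u^k$. Replacing $\partial$ by $u\partial$ multiplies it by $u^{\binom k2}$.

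Now let $f:(X,\sF)\to T$ be a family of foliations. Let $D$ be a line bundle on $X$ and $A$ a line bundle on $T$. The derivations defined by $\Omega_{X/T}\to\cK$ are $\cO_T$-linear. So sections $\sigma_j$ of $D+c_jA$, for $1\leq j\leq k$, have a well-defined Wronskian on $X^\circ$, even when the integers $c_j$ differ. If $N$ divides $\binom k2$, it extends to a section
\begin{equation}\label{wr}
\Wr(\sigma_1,\dots,\sigma_k)\in H^0\Big(X,\ kD+\tbinom k2K_\sF+\big(\textstyle\sum_jc_j\big)A\Big).
\end{equation}
This construction commutes with restriction to fibers.

The next lemma is the only place in this section where we use that the foliation is log canonical. A valuation centered at $p$ is applied to sections of line bundles by means of a trivialization at $p$.

\begin{lem}\label{chart}
Let $\sF$ be a log canonical foliation by curves on a normal projective variety $X$ of dimension $n$, and let $p\in X$. Let $W$ and $\partial$ be as in Section~\ref{cover}, and let $w\in W$ lie over $p$. Then there are a valuation $\nu:\cO_{W,w}\setminus\{0\}\to\bZ_{\geq0}^n$, a vector $\kappa\in\bZ^n$ and a homomorphism $\ell:\bZ^n\to\bC$ with the following properties.
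\begin{enumerate}[(a)]
\item For $h\in\cO_{X,p}$, the order $\ord_ph$ is at most the sum of the entries of $\nu(h)$.
\item If the numbers $\ell(\nu(h_j))$ are pairwise distinct, then $\Wr(h_1,\dots,h_k)\neq0$ and
\[\nu\big(\Wr(h_1,\dots,h_k)\big)=\sum_j\nu(h_j)-\tbinom k2\kappa.\]
\item $\ell$ does not vanish identically on $\nu(\bC(X)^*)$.
\item Every very ample line bundle on $X$ has a section $\sigma$ with $\nu(\sigma)=d\kappa$ for some integer $d\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Y\to W$ be the functorial resolution \cite[Chapter 3]{Kol07}. It is a composition of blow-ups of $\partial$-invariant ideals, so $\partial$ lifts to a regular vector field on $Y$. We will choose a point $y\in Y$ over $w$, analytic coordinates $x_1,\dots,x_n$ at $y$, and a monomial order. Then $\nu(h)$ is the least exponent in the Taylor series of $h$, and (a) is clear. We will arrange that
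\begin{equation}\label{leading}
\partial x^\alpha=\ell(\alpha)x^{\alpha-\kappa}+(\text{terms with exponent}>\alpha-\kappa).
\end{equation}
There are two cases.
\begin{enumerate}
\item Suppose that $w$ is not fixed. Take any $y$ over $w$. Then $\partial$ does not vanish at $y$, so we can choose coordinates with $\partial=\partial/\partial x_n$. We use the lexicographic order, comparing exponents of $x_1$ first. Then \eqref{leading} holds with $\kappa=(0,\dots,0,1)$ and $\ell(\alpha)=\alpha_n$.

The $x_n$-axis has nonconstant image in $W$, hence in $X$. So in any projective embedding of $X$ there is a hyperplane through $p$ which does not contain this image. This gives (d), and (c) follows.

\item Suppose that $w$ is fixed. The fiber over a fixed point of the blow-up of an invariant ideal is a projective scheme on which $\partial$ acts linearly. It contains a fixed point by Borel's theorem. So there is a fixed point $y$ over $w$.

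If $y$ were nilpotent, then $\ord_y\partial^jh$ would tend to infinity with $j$ for every $h\in\fm_w$. By Theorem~\ref{izumi}(1), $w$ would be nilpotent, contradicting Theorem~\ref{nilp}. So there are coordinates with
\[\partial x_i\equiv\lambda_ix_i\mod(x_1,\dots,x_{i-1})+\fm_y^2,\]
where not all $\lambda_i$ vanish. We order monomials by degree and then lexicographically. Then \eqref{leading} holds with $\kappa=0$ and $\ell(\alpha)=\sum\lambda_i\alpha_i$.

Here (d) is trivial. Approximating the coordinates by regular functions, we see that $\nu$ has value group $\bZ^n$. The subgroup $\nu(\bC(X)^*)$ has finite index, which gives (c).
\end{enumerate}
To prove (b), we may assume that $h_j$ has least term $x^{\alpha_j}$. By \eqref{leading}, the function $\partial^ih_j$ is the sum of $q_i(\ell(\alpha_j))\,x^{\alpha_j-i\kappa}$ and of terms with larger exponent, where
\[q_i(z)=\prod_{r=0}^{i-1}\big(z-r\ell(\kappa)\big)\]
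is monic of degree $i$. So the coefficient of $\Wr$ at the exponent in (b) is the Vandermonde determinant of the $\ell(\alpha_j)$, and no smaller exponent occurs.
\end{proof}

\subsection{Sections with small multiplicity}
For the rest of this section, $f:(X,\sF)\to T$ is a locally stable family over a quasi-projective scheme, and $A$ is a very ample line bundle on $T$.

\begin{prop}\label{key}
Let $H$ be an ample $\bQ$-line bundle on $X$. Suppose that $H+K_\sF$ is $f$-ample, and that $H-B$ is $f$-ample for some $f$-very ample line bundle $B$. Fix a point $p\in X_t$, a number $\epsilon>0$ and an integer $r\geq1$. Then for some $m>0$ there are $r$ sections of $m(H+K_\sF)$ on $X$ whose restrictions to $X_t$ are linearly independent and have order at most $\epsilon m$ at $p$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{chart} to $(X_t,\sF_t)$ and $p$. Replacing $N$ by a multiple, we may assume that $NH$ is a line bundle. Put $D(a,b,c)=aH+bK_\sF+cA$. Let $\Gamma\subset\bZ^n\times\bZ^3$ be the semigroup of all
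\[\big(\nu(\sigma|_{X_t}),a,b,c\big),\qquad a,b\in N\bZ,\quad c\in\bZ,\]
where $\sigma$ is a section of $D(a,b,c)$ on $X$ with $\sigma|_{X_t}\neq0$. Let $\Lambda$ and $\cC$ be as in Theorem~\ref{semigroup}. The proof has four steps.
\begin{enumerate}
\item We first list some elements of $\Lambda$ and of the closure $\overline\cC$.
\begin{enumerate}[(i)]
\item We have $(0,0,0,1)\in\Gamma$. If $a,b,c$ are rational and $D(a,b,c)$ is ample, then $(0,a,b,c)\in\overline\cC$.
\item For rational $(a,b,c)$ near $(1,0,0)$, we have $(\kappa,a,b,c)\in\overline\cC$.
\item There is an $e\in\bZ^n$ with $(e,0,0,0)\in\Lambda$ and $\ell(e)\neq0$.
\end{enumerate}
Here (i) is clear. For (ii), note that $D=D(a,b,c)$ is ample and that $D-B$ is ample on $X_t$. By Lemma~\ref{chart}(d), some multiple $mD|_{X_t}$ has a section of value $md\kappa$. Since $X_t$ is proper and $D$ is ample, a power of this section lifts to $X$. So $(d\kappa,a,b,c)\in\overline\cC$, and (ii) follows from (i) by convexity. Finally, every rational function on $X_t$ is a ratio of restrictions of two sections of a multiple of $H$. So (iii) follows from Lemma~\ref{chart}(c).

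\item Let $\Omega$ be the image of $\cC$ under the projection forgetting $c$. It is convex and open in its linear span. For $z\in\Omega$ put
\[g(z)=\inf\{c\mid(z,c)\in\cC\}.\]
Since $(0,0,0,1)\in\Gamma$, we have $\c\cC=\{(z,c)\mid z\in\Omega,\ c>g(z)\}$. The function $g$ is convex, so it is either identically $-\infty$ or finite and locally Lipschitz. We identify $e$ with $(e,0,0)$ and put $\theta=(-\kappa,0,1)$. Both vectors lie in the span of $\Omega$.

\item \emph{Claim.} If $\delta>0$ and $z,\ z+\delta\theta\in\Omega$, then $g(z+\delta\theta)\leq g(z)$.

We may assume that $g$ is finite. Suppose first that $z$ and $\delta$ are rational and that the segment $z+[-\delta,\delta]e$ also lies in $\Omega$. Fix $\eta>0$. For $m$ large and divisible and for each integer $j$ with $|j|\leq m\delta$, put
\[c_j=\big\lceil m\,g(z+\tfrac jme)+m\eta\big\rceil.\]
The points $(mz+je,c_j)$ lie in $\Lambda$. After division by $m$, they lie in a fixed compact subset of $\cC$. By Theorem~\ref{semigroup} they belong to $\Gamma$, so they come from sections $\sigma_j$.

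There are $k=2m\delta+1$ of these sections. Their degrees differ only in $c$, and $\ell$ takes distinct values on their valuations. Moreover, $\binom k2=km\delta$ is divisible by $N$. By \eqref{wr} and Lemma~\ref{chart}(b), their Wronskian shows that
\[\Big(km(z+\delta\theta),\ \sum_jc_j\Big)\in\Gamma.\]
Hence $g(z+\delta\theta)\leq\frac1{km}\sum_jc_j$. Letting $m\to\infty$ and then $\eta\to0$, we obtain
\begin{equation}\label{mean}
g(z+\delta\theta)\leq\frac1{2\delta}\int_{-\delta}^{\delta}g(z+ue)\,du.
\end{equation}
By continuity, \eqref{mean} holds for every $z\in\Omega$ and all small $\delta>0$.

If $g$ is differentiable at $z$, the right hand side of \eqref{mean} is $g(z)+o(\delta)$. So the derivative of $g$ in the direction $\theta$ is nonpositive almost everywhere. As $g$ is locally Lipschitz, the claim follows.

\item Choose a rational point $\zeta=(\alpha_0,a_0,b_0,c_0)\in\cC$, and let $\tau>0$ be small and rational. Since $\cC+\overline\cC\subset\cC$, we get from (ii) that
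\[(\tau\alpha_0+\kappa,1,0,0)=\tau\zeta+(\kappa,1-\tau a_0,-\tau b_0,-\tau c_0)\in\cC.\]
As $H+K_\sF+cA$ is ample for large $c$, we get in the same way from (i) that $(\tau\alpha_0,1,1)\in\Omega$. By the claim,
\[g(\tau\alpha_0,1,1)\leq g(\tau\alpha_0+\kappa,1,0)<0.\]
Thus $(\tau\alpha_0,1,1,0)\in\cC$.

By Theorem~\ref{semigroup}, for $m$ large and divisible there are sections of $m(H+K_\sF)$ whose restrictions to $X_t$ have the values $m\tau\alpha_0+je$, for $1\leq j\leq r$. These restrictions are linearly independent. By Lemma~\ref{chart}(a), their orders at $p$ are at most $\epsilon m$ if $\tau$ is small and $m$ is large.\qedhere
\end{enumerate}
\end{proof}

\begin{lem}\label{boundary}
Let $H$ be as in Proposition~\ref{key}, let $T$ be reduced, and let $s>0$ be rational. Then there is a rational multiple $\Delta\geq0$ of a relative Cartier divisor such that $\Delta\sim_\bQ s(H+K_\sF)$ and $(X_t,\Delta_t)$ is klt for every $t\in T$.
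\end{lem}
\begin{proof}
Let $m>2s$ and let $U\subset H^0(X,m(H+K_\sF))$ be finite dimensional. We say that $U$ is \emph{good at $t$} if its image in $H^0(X_t,m(H+K_\sF))$ has dimension greater than $\dim T$, and if the base ideal $\mathfrak b_t$ of this image makes $(X_t,\mathfrak b_t^{2s/m})$ klt. By Bertini's theorem, the latter condition means that $(X_t,\frac{2s}m\operatorname{div}(\sigma|_{X_t}))$ is klt for general $\sigma\in U$.

Being good is an open condition on $t$. It is preserved if we enlarge $U$, or replace $U$ by the span of the $j$-fold products of its elements. By Proposition~\ref{key}, Theorem~\ref{izumi}(2) and the quasi-compactness of $X_t$, for each $t$ there is a $U$ which is good at $t$. By the quasi-compactness of $T$, there is a $U$ which is good at every $t$.

Take general $\sigma_1,\dots,\sigma_k\in U$, with divisors $D_1,\dots,D_k$. A dimension count shows that no $D_i$ contains a fiber. It also shows that, for each $t$, the pair $(X_t,\frac{2s}mD_{i,t})$ is klt for all but at most $\dim T$ indices $i$. By Noetherian induction there is a $c>0$, depending only on $U$, such that all the pairs $(X_t,cD_{i,t})$ are klt.

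Put $\Delta=\frac s{km}\sum_iD_i$. On each fiber, $\Delta_t$ is a nonnegative combination of klt boundaries with total weight at most
\[\frac12+\frac{s\dim T}{kmc}.\]
For large $k$ this is at most one, so $(X_t,\Delta_t)$ is klt.
\end{proof}

\subsection{Weak positivity}
\begin{thm}\label{wp_line}
Let $s>0$ be rational. If $L=K_{X/T}+sK_\sF$ is $f$-ample, then it is weakly positive.
\end{thm}
\begin{proof}
We may assume that $T$ is reduced. Fix an $f$-very ample line bundle $B$ and an integer $a>0$ such that $aL+K_\sF$ and $aL-B$ are $f$-ample. Let $u_0$ be the infimum of the positive rational numbers $u$ for which $L+uA$ is ample.

For such a $u$, apply Lemma~\ref{boundary} to $H=a(L+uA)$. We get a family of klt pairs with
\[K_{X/T}+\Delta\sim_\bQ L+sH=(1+sa)\Big(L+\frac{sa}{1+sa}\,uA\Big).\]
This class is $f$-ample, so it is weakly positive by Theorem~\ref{ksba}. By Lemma~\ref{basic}(4), $u_0\leq\frac{sa}{1+sa}u$. Since $a$ does not depend on $u$, we conclude that $u_0=0$. Now apply Lemma~\ref{basic}(3).
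\end{proof}

To pass to direct images, we use a version of the cyclic covering trick which works on all fibers at once.

\begin{lem}\label{summand}
Let $T$ be reduced, and let $M$ be a line bundle on $X$ such that $H=M-K_{X/T}$ is ample. Then $f_*M$ is a direct summand of $g_*\omega_{Z/T}$ for a family $g:Z\to T$ of klt stable varieties.
\end{lem}
\begin{proof}
Choose $q$ with $\binom q2\geq\dim X$. Choose $k\geq3$ divisible by $N$ such that $kH$ is globally generated and $K_{X/T}+(k-1)H$ is $f$-ample. On $X\times\bP^q$ put
\[\cN=\big(M\otimes\omega_{X/T}^{[-1]}\big)\boxtimes\cO(q+1),\]
and let $D$ be the divisor of a general member of a finite dimensional space of sections of $\cN^{[k]}$ which generates its direct image on $X$.

The forms of degree $k(q+1)$ having a singular point whose Hessian has rank at most one form a cone of codimension at least $1+\binom q2>\dim X$. So no fiber $D_x$, for $x\in X$, is defined by such a form. At each singular point of $D_x$, a general plane section is therefore a node, and $(\bP^q,D_x)$ is log canonical. Pulling back to a log resolution of $X_t$ and applying inversion of adjunction, we see that $(X_t\times\bP^q,D_t)$ is log canonical. Hence $(X_t\times\bP^q,(1-\frac1k)D_t)$ is klt for every $t$.

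Let $\pi:Z=\Spec\bigoplus_{j=0}^{k-1}\cN^{[-j]}\to X\times\bP^q$ be the cyclic cover branched along $D$. By Definition~\ref{family}(2), $Z$ is flat over $T$ and its fibers are the corresponding cyclic covers, which are klt. The class $K_{Z/T}$ is the pullback of $K_{X\times\bP^q/T}+(1-\frac1k)D$, which is ample over $T$. Finally,
\[\pi_*\omega_{Z/T}=\bigoplus_{j=0}^{k-1}\mathscr H\!om\big(\cN^{[-j]},\omega_{X\times\bP^q/T}\big),\]
and the summand with $j=1$ is $M\boxtimes\cO_{\bP^q}$.
\end{proof}

\begin{thm}\label{wp_bundle}
Let $M_1,\dots,M_k$ be line bundles on $X$. Suppose that each $M_i-K_{X/T}$ is $f$-ample and is a positive multiple of $K_{X/T}+s_iK_\sF$ for some rational $s_i>0$. Then $V=\bigoplus_if_*M_i$ is locally free and commutes with base change, and all its tensor powers are weakly positive.
\end{thm}
\begin{proof}
The first assertion follows from Kawamata--Viehweg vanishing on the fibers.

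Fix an integer $d>0$. Embed $T$ in a projective space by $A$, and pull back the map raising the coordinates to the $d$-th power. This gives a finite flat surjective morphism $T'\to T$ on which $A=dA'$ for an ample line bundle $A'$. On the family over $T'_{\rm red}$, each $M_i+A'-K_{X/T}$ is ample by Theorem~\ref{wp_line} and Lemma~\ref{basic}. By Lemma~\ref{summand} and Theorem~\ref{ksba}, the bundle $V\otimes A'$ on $T'_{\rm red}$ is a direct summand of the pullback of a nef vector bundle from a product of moduli stacks of stable varieties.

Tensor powers of nef bundles are nef. So $V^{\otimes e}\otimes A'^{\otimes e}$ is weakly positive for every $e$. By Lemma~\ref{basic}(2), the class $\cO(1)+\frac edA$ is weakly positive on $\bP(V^{\otimes e})$ over $T$. We conclude by letting $d\to\infty$.
\end{proof}

Since $mL-K_{X/T}=(m-1)\big(K_{X/T}+\frac{ms}{m-1}K_\sF\big)$ is $f$-ample for large $m$, this completes the proof of Theorem~\ref{main_wp}.

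\section{The moduli space}
Fix a type $(n,N,s,v)$. Let $\cM$ be the stack of families of foliations of index $N$ whose fibers are stable of this type. For such a family we put $L=K_{X/T}+sK_\sF$.

\subsection{The moduli stack}
\begin{thm}\label{stack}
The stack $\cM$ is a separated Deligne--Mumford stack. It is the quotient of a scheme of finite type by a linear algebraic group.
\end{thm}
\begin{proof}
There are three steps.
\begin{enumerate}
\item \emph{Claim.} The stable foliated varieties of the given type are bounded.

The divisor $NL$ is Cartier and ample, and
\[(s+1)L-K_X=s\big(K_X+(s+1)K_\sF\big)\]
is ample. By \cite[Theorem 1.1 and Lemma 1.2]{Kol93}, there is an $m$, depending only on the type, such that $mL$ is very ample and has no higher cohomology. As $L^n\leq v$, the polarized varieties $(X,mL)$ are bounded. So $K_\sF\cdot L^{n-1}=\frac1s(L-K_X)\cdot L^{n-1}$ is bounded.

The image of $\Omega_X\to\cO_X(K_\sF)$ is thus a torsion free quotient of $\Omega_X$ of bounded degree. Such quotients form a bounded family by Grothendieck's lemma \cite[Lemma 1.7.9]{HL10}, and so do their reflexive hulls $\cO_X(K_\sF)$.

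\item \emph{Claim.} $\cM$ is a quotient stack of finite type.

Choose $e$ such that all the sheaves $\cO_X(K_\sF+emL)$ are globally generated and have no higher cohomology. Consider families together with bases of $f_*\cO_X(mL)$ and of $f_*\cK(emL)$. Such data define a point of a Hilbert scheme, a point of a relative Quot scheme over it, and a point of the scheme of homomorphisms $\Omega_{X/T}\to\cK$ over that. By (1), only finitely many Hilbert polynomials occur.

On this parameter scheme we impose the defining conditions in turn. It is an open condition that $X_t$ is a normal variety, that $\cK_t$ is reflexive of rank one, and that $\Omega_{X_t}\to\cK_t$ is surjective in codimension one. The condition in Definition~\ref{family}(2) for $|j|\leq N$ is represented by a locally closed decomposition \cite[Theorem 21]{Kol08}. After that, invertibility of $\omega_{X/T}^{[N]}$ and $\cK^{[N]}$ is open, and it implies the condition for all $j$. The klt, ampleness and volume conditions are open, and so is log canonicity of $\sF_t$ by Lemma~\ref{open}. Finally, we pass to the scheme of isomorphisms $\cO_X(1)\cong\cO_X(mL)$, and to the open set where the given sections are bases. On each part where the two ranks are constant, $\cM$ is the quotient by the product of two general linear groups.

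\item \emph{Claim.} $\cM$ is separated.

Let $(X_i,\sF_i)\to T$, for $i=1,2$, be stable families over a smooth affine curve, with an isomorphism over $T\setminus\{0\}$. Let $Y$ be the normalization of its graph, with projections $\pi_i$ and induced foliation $\sG$.

A $\pi_i$-exceptional divisor $E$ is a component of the fiber $Y_0$, so it is $\sG$-invariant. Hence $a(E,\sF_i)\geq0$ by Lemma~\ref{open}. Also $a(E,X_i)\geq0$, because $(X_i,X_{i,0})$ is plt by inversion of adjunction and $X_{i,0}$ is Cartier. Thus $K_{Y/T}+sK_\sG-\pi_i^*L_i$ is effective and $\pi_i$-exceptional. So both $X_1$ and $X_2$ are the $\Proj$ of the section ring of $K_{Y/T}+sK_\sG$, and the isomorphism extends over $T$.
\end{enumerate}
The diagonal of $\cM$ is affine by (2) and proper by (3), hence finite. As we are in characteristic zero, $\cM$ is Deligne--Mumford.
\end{proof}

By \cite{KM97}, $\cM$ has a coarse moduli space $\mathsf M$, which is a separated algebraic space of finite type.

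\subsection{An ample line bundle}
By boundedness, we can fix $m$ divisible by $N$ such that, in every stable family, the line bundles
\[M_1=mL\qquad\text{and}\qquad M_2=2NM_1+NK_\sF\]
are $f$-very ample and satisfy the hypotheses of Theorem~\ref{wp_bundle}. Put $V_i=f_*M_i$. We then fix $d>0$ such that
\begin{equation}\label{mult}
\Sym^dV_1\otimes\Sym^dV_2\longrightarrow Q:=f_*\cO_X(dM_1+dM_2)
\end{equation}
is surjective and its kernel defines $X$ in $\bP(V_1)\times_T\bP(V_2)$. The sheaf $Q$ is locally free and commutes with base change. Products of $N$ Wronskians of pairs of sections give a map
\[\beta:\Sym^N\big(\textstyle\bigwedge^2V_1\big)\longrightarrow V_2.\]

On a fiber, $\beta$ is nonzero, and any nonzero multiple of it determines the foliation. Indeed, it determines the rational functions
\[\frac{\Wr(\sigma_0,\sigma_1)^{N-1}\Wr(\sigma_0,\sigma_2)}{\Wr(\sigma_0,\sigma_1)^N}=\frac{\partial(\sigma_2/\sigma_0)}{\partial(\sigma_1/\sigma_0)}.\]

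Define a line bundle on $\cM$ by
\[\lambda=\det Q\otimes\det V_2.\]
A power of $\lambda$ descends to $\mathsf M$. The following is a variant of the ampleness criteria of \cite{Kol90} and \cite[Chapter 4]{Vie95}.

\begin{lem}\label{ample}
Let $T$ be a quasi-projective scheme with a very ample line bundle $A$ and a morphism $T\to\cM$. Let $\Sigma\subset T$ be a finite set of points at which $T\to\mathsf M$ is quasi-finite. Then for some $a,b>0$ there is a section of $\lambda^a\otimes A^{-b}$ which vanishes at no point of $\Sigma$.
\end{lem}
\begin{proof}
We may assume that $T$ is connected. Let $r_1$, $r_2$ and $q$ be the ranks of $V_1$, $V_2$ and $Q$. Let $P_i\to T$ be the bundle of lines in $V_i^{\oplus r_i}$, and let $P=P_1\times_TP_2$. On $P$ there are universal maps
\[u_1:\cO^{\oplus r_1}\to V_1(1,0),\qquad u_2:\cO^{\oplus r_2}\to V_2(0,1).\]
Let $P^\circ$ be the open set where both are invertible. It parametrizes pairs of projective frames.

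Composing $\Sym^du_1\otimes\Sym^du_2$ with \eqref{mult} and taking maximal minors, we get sections of $(\det Q)(dq,dq)$. The entries of the matrix
\[\operatorname{adj}(u_2)\circ\beta\circ\Sym^N\big(\textstyle\bigwedge^2u_1\big)\]
are sections of $(\det V_2)(2N,r_2-1)$. The products of these two kinds of sections are sections of $\lambda(e_1,e_2)$ for some $e_1,e_2>0$. They have no common zero on $P^\circ$, so they define a morphism $\gamma$ from $P^\circ$ to a projective space.

The image of a point under $\gamma$ determines the embedded fiber $X_t\subset\bP^{r_1-1}\times\bP^{r_2-1}$ together with its foliation. Stable foliated varieties have finite automorphism groups. Hence $\gamma$ is quasi-finite at every point of $P^\circ$ over $\Sigma$. Choose one such point over each point of $\Sigma$, and call this set $\Sigma'$.

Let $\cI$ be the base ideal of our sections, and let $\pi:P'\to P$ be its blow-up. Choose a projective compactification $\overline{P'}$ to which $\gamma$ and $A$ extend. The points of $\Sigma'$ are isolated in their fibers. So Stein factorization shows that $\gamma^*\gamma_*A^{-1}\to A^{-1}$ is surjective at these points. For large $a$, there is therefore a section of $\gamma^*\cO(a)\otimes A^{-1}$ which vanishes at no point of $\Sigma'$. Since $\pi_*(\cI^a\cO_{P'})=\cI^a$ for large $a$, it gives a section of $\lambda^a(ae_1,ae_2)\otimes A^{-1}$ on $P$. This section is a map
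\[\varphi:E:=\Sym^{ae_1}(V_1^{\oplus r_1})\otimes\Sym^{ae_2}(V_2^{\oplus r_2})\longrightarrow\lambda^a\otimes A^{-1}\]
on $T$ which is surjective at every point of $\Sigma$.

The bundle $E$ is a direct summand of a tensor power of $V_1^{\oplus r_1}\oplus V_2^{\oplus r_2}$. So it is weakly positive by Theorem~\ref{wp_bundle}, and $\cO(2)\otimes A$ is ample on $\bP(E)$. Hence, for some $k>0$, there is a section of $\Sym^{2k}E\otimes A^k$ which vanishes at none of the points of $\bP(E)$ defined by $\varphi$ over $\Sigma$. Its image in $\lambda^{2ak}\otimes A^{-k}$ is the required section.
\end{proof}

\begin{thm}\label{qp}
The coarse moduli space $\mathsf M$ is a quasi-projective scheme, and $\lambda$ is an ample $\bQ$-line bundle on it.
\end{thm}
\begin{proof}
There are two steps.
\begin{enumerate}
\item \emph{Claim.} Let $\cZ\to\cM$ be finite and representable. If the coarse space $Z$ of $\cZ$ is a scheme, then $\lambda$ is ample on $Z$.

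Fix $z\in Z$ and a dense affine open neighborhood $Z_0$ of $z$. By Chow's lemma in the form of \cite[Corollary 2.6]{Con07}, there is an ideal $\cJ$, trivial on $Z_0$, whose blow-up $\rho:Z'\to Z$ is quasi-projective. Let $A$ be ample on $Z'$.

The stack $\cZ'=\cZ\times_ZZ'$ is a separated Deligne--Mumford quotient stack with quasi-projective coarse space $Z'$. By \cite[Theorem 2.1]{KV04}, it admits a finite flat surjective morphism $T\to\cZ'$ from a scheme. Then $A$ is ample on $T$, and $T\to\mathsf M$ is quasi-finite over $Z_0$. Apply Lemma~\ref{ample}, with a power of $A$, to the points of $T$ over $z$, and take the norm along $T\to\cZ'$. After raising to a power, we obtain a section $\sigma$ of $\lambda^a\otimes A^{-b}$ on $Z'$ with $\sigma(z)\neq0$, for some $a,b>0$.

Choose a section $h$ of a power $A^c$ whose nonvanishing locus is an affine neighborhood of $z$ contained in $Z_0$. Then $\sigma^ch^b$ is a section of $\lambda^{ac}$ whose nonvanishing locus has the same properties. For large $k$ we have $\rho_*(\cJ^k\cO_{Z'})=\cJ^k$. So a power of $\sigma^ch^b$ descends to $Z$, with the same nonvanishing locus. These affine open sets cover $Z$, which proves the claim.

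\item There is a finite surjective morphism $Z\to\cM$ from a scheme \cite[Th\'eor\`eme 16.6]{LMB00}. By (1), $Z$ is quasi-projective, so every finite subset of $Z$ lies in an affine open set. This property descends along the finite surjection $Z\to\mathsf M$ by \cite[Corollary 48]{Kol12}. In particular, $\mathsf M$ is a scheme. We conclude by applying (1) to $\cZ=\cM$.\qedhere
\end{enumerate}
\end{proof}

\section{Applications}
We now relate these moduli spaces to birational classification. By a \emph{minimal foliation of general type} we mean a canonical foliation by curves on a projective klt variety whose canonical divisor is nef and big. By McQuillan's minimal model theorem \cite{McQ04}, every canonical foliation by curves with big canonical divisor on a projective variety with quotient singularities is birational to a minimal one.

\begin{thm}\label{model}
Let $(X_1,\sF_1)$ be a minimal foliation of general type. Up to isomorphism, there is a unique minimal foliation $(X,\sF)$ birational to it such that, for all sufficiently large $s$,
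\begin{enumerate}[(a)]
\item $K_X+sK_\sF$ is ample, and
\item $a(E,X)+s\,a(E,\sF)\geq0$ for every divisor $E$ over $X$.
\end{enumerate}
It is stable of some type $(n,N,s,v)$. For a fixed type, the assignment $(X_1,\sF_1)\mapsto(X,\sF)$ embeds the set of birational classes whose model has that type into the set of points of the quasi-projective scheme $\mathsf M$.
\end{thm}
\begin{proof}
Let $n=\dim X_1$, and choose $N_1$ such that $N_1K_{\sF_1}$ is Cartier. We construct $X$ in two steps.
\begin{enumerate}
\item Since $X_1$ is klt, only finitely many divisors $E$ satisfy $a(E,X_1)<0$ and $a(E,\sF_1)=0$. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\bQ$-factorial model $X_2\to X_1$ extracting exactly these divisors. Then $K_{\sF_2}$ is the pullback of $K_{\sF_1}$, and $a(E,X_2)\geq a(E,X_1)>-1$ for every $E$. If $a(E,X_2)<0$, then $a(E,\sF_2)\geq1/N_1$. So (b) holds on $X_2$ for all $s\geq N_1$.

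\item Fix $s_0>2nN_1$ such that $K_{X_2}+s_0K_{\sF_2}$ is big. As $s_0K_{\sF_2}$ is nef and big, it is $\bQ$-linearly equivalent to a klt boundary. By \cite{BCHM10}, there is a $(K_{X_2}+s_0K_{\sF_2})$-minimal model program ending with a model $X_3$.

At each step, the extremal ray is negative for the canonical divisor of the variety. So it contains a curve of anticanonical degree at most $2n$. Since $s_0>2nN_1$, the ray is trivial for the canonical divisor of the foliation. Thus $N_1$ times this divisor remains nef and Cartier, the discrepancies of the foliation do not change, and those of the variety do not decrease. In particular, (b) holds on $X_3$.

By the base point free theorem, $K_{X_3}+sK_{\sF_3}$ is semiample for every rational $s>s_0$. It contracts exactly the curves on which both $K_{X_3}$ and $K_{\sF_3}$ have degree zero. So the resulting morphism $X_3\to X$ is independent of $s$, and it is crepant for both the variety and the foliation. Hence $(X,\sF)$ is minimal and satisfies (a) and (b).
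\end{enumerate}
If $(Y,\sG)$ is a common resolution of two models satisfying (a) and (b), then each of them is the $\Proj$ of the section ring of $K_Y+sK_\sG$ for large $s$. This proves uniqueness. The model is stable by (a), and the last assertion follows from Theorem~\ref{main}.
\end{proof}

\begin{rmk}
For $n=2$, the model in Theorem~\ref{model} is the minimal partial du Val resolution of the canonical model. The proof of the boundedness theorem in \cite{Che21a} shows that a single type $(n,N,s,v)$ covers all canonical models with a given Hilbert function. So these canonical models correspond to distinct points of one quasi-projective moduli space. One cannot expect them to form a constructible subset, because having canonical singularities is not a constructible condition in families of foliations (see \cite{SSV25}). This is the reason for allowing log canonical foliations in Theorem~\ref{main}.
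\end{rmk}

\end{document}
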